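# The optimal convergence rate of monotone schemes for degenerate convection–diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard monotone schemes for $u_t+\operatorname{div}f(u)=\Delta A(u)$ on Cartesian grids converge in $L^1$ at the rate $h^{1/2}$. This holds in every dimension, for all bounded $BV$ data, all Lipschitz $f$ and all nondecreasing Lipschitz $A$. The rate is optimal. The best previous exponents were $1/3$ in one dimension and $2/(19+d)$ in dimension $d$. On unstructured admissible meshes we prove the rate $h^{1/4}$, which matches the best rate known for $A=0$.

## 1. The problem and the results

Let $\Omega$ be $\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $u$ be the entropy solution [1, 5] of
$$\partial_tu+\operatorname{div}f(u)=\Delta A(u),\qquad u(0)=u_0\in L^1\cap L^\infty\cap BV(\Omega).\tag{1}$$
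We assume that $f$ is $\Lambda$-Lipschitz and that $A$ is nondecreasing and $a$-Lipschitz, with $\Lambda\ge0$ and $a>0$. By the maximum principle, locally Lipschitz nonlinearities are also covered. The function $A$ may be constant on intervals, so shocks can form. Put
$$V=|u_0|_{BV},\qquad \ell(t)=\Lambda t+\sqrt{at}.$$

**Meshes.** An admissible mesh [9] consists of convex polyhedra $K$, of diameter $h_K$, and points $x_K\in\overline K$. If $K$ and $L$ share a face $\sigma=K|L$, then $x_L-x_K=d_\sigma e_{KL}$, where $d_\sigma>0$ and $e_{KL}$ is the outer unit normal of $K$. A mesh of $\mathbb T^d$ is a periodic mesh of $\mathbb R^d$ with finitely many cells per period. We set $h=\max h_K$ and assume
$$h_K|\partial K|\le\gamma|K|.\tag{2}$$
For a Cartesian grid of cubes, $x_K$ is the centre of $K$ and $h$ denotes the side length.

**Schemes.** The numerical flux $F_{KL}(p,q)$ is nondecreasing in $p$, nonincreasing in $q$, and $\Lambda$-Lipschitz in each variable. It satisfies $F_{KL}(p,q)=-F_{LK}(q,p)$ and $F_{KL}(p,p)=f(p)\cdot e_{KL}$. On Cartesian grids it depends on $K,L$ only through $e_{KL}$. Define
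$$(\mathcal A_hv)_K=\frac1{|K|}\sum_{L}|\sigma|\Big(F_{KL}(v_K,v_L)-\frac{A(v_L)-A(v_K)}{d_\sigma}\Big).$$
We identify grid functions with piecewise constant functions. Let $\Pi$ denote cell averaging, and put $v^0=\Pi u_0$ and $t_n=nk$. We consider three schemes:

* *Semi-discrete:* $v'+\mathcal A_hv=0$, with solution $v(t)=S_h(t)v^0$.
* *Implicit:* $v^n=J_kv^{n-1}$, where $J_k=(I+k\mathcal A_h)^{-1}$ and $k>0$ is arbitrary.
* *Explicit,* on Cartesian grids: $v^n=E_kv^{n-1}$, where $E_k=I-k\mathcal A_h$, under the usual CFL condition $2dk(\Lambda/h+a/h^2)\le1$.

For $f=0$ and $A(u)=u^\beta$, the implicit scheme is the one studied by Chainais-Hillairet, Jüngel and Schuchnigg [3]. They show that it dissipates the zeroth-order entropies, and they identify the lack of a discrete chain rule as the obstacle to going further. The same obstacle has limited the error analysis of (1).

### Previous results

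Convergence without a rate was proved in [8, 10, 12]. On Cartesian grids the following $L^1$ rates were known.

| Setting | Rate | Reference |
|---|---|---|
| $A=0$ | $h^{1/2}$, sharp | Kuznetsov [15]; Tang–Teng [19] |
| Linear equations; linear $A$ with $d=1$ | $h^{1/2}$ | [4]; [11] |
| General $A$, $d=1$ | $h^{1/11}$ | Karlsen–Koley–Risebro [11] |
| General $A$, $d=1$, $A(u_0)_x\in BV$ | $h^{1/3}$ | Karlsen–Risebro–Storrøsten [13] |
| General $A$, any $d$, local $L^1$ norm | $h^{2/(19+d)}$ | Karlsen–Risebro–Storrøsten [14] |

The last two results assume a split flux $F(p,q)=F_1(p)+F_2(q)$. The question of the optimal exponent is left open in [14].

On unstructured meshes, the best general rate for $A=0$ is $h^{1/4}$ [2, 6, 9, 20]. With diffusion, Ohlberger [18] obtained a posteriori estimates. Hilbert-space methods such as [17] treat degenerate diffusion but do not cover shocks. I know of no a priori rate for the general equation (1) on such meshes.

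### New results

**Theorem 1.** *On Cartesian grids in $\mathbb R^d$ or $\mathbb T^d$ there is a constant $C$, depending only on $d$, such that the semi-discrete scheme satisfies*
$$\|u(t)-v(t)\|_1\le CV\big(h+\sqrt{h\,\ell(t)}\big)\qquad\text{for all }t\ge0.\tag{3}$$
*The explicit scheme satisfies (3) at the times $t_n$. The implicit scheme satisfies*
$$\|u(t_n)-v^n\|_1\le CV\Big(h+\sqrt{h\,\ell(t_n)}+\Lambda\sqrt{kt_n}+\sqrt{ak}\,\log(n+1)\Big).\tag{4}$$

The exponent $1/2$ cannot be improved in this class. Indeed, it is attained by linear advection of discontinuous data with values in an interval where $A$ is constant [19].

**Theorem 2.** *On every admissible mesh of $\mathbb T^d$ satisfying (2), the implicit scheme with $h,k\le1$ satisfies*
$$\max_{t_n\le T}\|u(t_n)-v^n\|_1\le C(h+k)^{1/4},$$
*where $C$ depends only on $d,\gamma$ and upper bounds for $T,\Lambda,a,V,\|u_0\|_2$.*

Theorem 1 and the entropy decay of [3] together give an error bound for all times.

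**Corollary 3.** *Let $\Omega=\mathbb T^d$, $f=F=0$, $A(u)=u^\beta$ with $\beta>1$, and $u_0\ge0$. On Cartesian grids with $h\le\frac12$ and $k\le h^2$, the implicit scheme satisfies*
$$\sup_{n\ge0}\|u(t_n)-v^n\|_1\le C(d,\beta,u_0)\,h^{1/2}|\log h|^{1/4}.$$

### The idea

Following Kuznetsov, we test the scheme with a Kruzhkov entropy averaged over the exact solution at a scale $\varepsilon$. As in [1, 5], we keep the parabolic dissipation of $u$. It was observed in [13, 14] that the equation makes the total dissipation continuous in the level variable. No such control is available for its directional components, which are what a mesh sees.

We avoid these components altogether. On Cartesian grids, we share the total dissipation among the edges $e$ in the proportions $(e\cdot\nu)^2$, where $\nu$ is the averaged normal of the level set of $u$. The errors of relative size $h/\varepsilon$ then either cancel between opposite edges or are absorbed by a square (Lemma 6). On unstructured meshes, we use the averaged normal of the level sets of the numerical solution, and freeze it at the levels where these sets are rough (Lemma 7).

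## 2. Preliminaries

Unless stated otherwise, $C$ depends only on $d$ and $\gamma$.

We use the standard properties of monotone schemes [8, 10, 12]. The maps $J_k$, $E_k$ and $S_h(t)$ conserve mass and are nonexpansive in $L^1$. On Cartesian grids they commute with grid translations, so they do not increase the total variation. Since $\mathcal A_h$ is Lipschitz on $\ell^1$, we have $J_{t/m}^m\to S_h(t)$ as $m\to\infty$. We also use
$$|u(t)|_{BV}\le V,\qquad \|\Pi u(t)-u(t)\|_1\le ChV,$$
and, on Cartesian grids, $|\Pi u(t)|_{BV}\le CV$.

**Reduction to smooth solutions.** Let $\eta_i$ be a sequence of mollifiers on $\mathbb R$. Replace $f$, $F_{KL}$ and $A$ by
$$f*\eta_i,\qquad \int F_{KL}(p-s,q-s)\eta_i(s)\,ds,\qquad (1-\tfrac1i)A*\eta_i+\tfrac ai\,\mathrm{id}.$$
This preserves all our assumptions and the constants $\Lambda,a$. Approximate $u_0$ in $L^1$ by uniformly bounded $C_c^\infty$ functions whose variations tend to $V$.

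The exact solutions converge in $L^1_{\rm loc}$ at each time, by $BV$ compactness and uniqueness of entropy solutions [1, 5]. For fixed $h$ and $k$, the discrete solutions converge in $L^1$, because the operators $\mathcal A_h$ converge pointwise and the solution maps are nonexpansive.

We may therefore assume that $f$ and $A$ are smooth, that $A(0)=0$ and $\inf A'>0$, and that $u$ is a smooth solution with bounded, integrable derivatives. No estimate below depends on $\inf A'$. Write $W=A(u)$.

**Lemma 4.** *For $t>0$, we have $\|\partial_tu(t)\|_1+\|\Delta W(t)\|_1\le CV\ell(t)/t$.*

On $\mathbb R^d$ this follows from the continuous dependence estimate of Cockburn and Gripenberg [7]. Here is a direct proof for both domains.

*Proof.* Let $\mathcal G=\partial_s+f'(u)\cdot\nabla+A'(u)\Delta$, and let $X$ be the associated diffusion process on $\mathbb R^d$. If $z$ is any first derivative of $u$, differentiating (1) gives $\frac d{ds}\int\phi z=\int z\,\mathcal G\phi$.

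For $g\in C_c^\infty(\Omega)$ with $|g|\le1$, and $s\le t$, put
$$\phi(s,x)=\mathbb E_{s,x}\,g(X_t),\qquad \chi(s,x)=\mathbb E_{s,x}\big[g(X_t)(X_t-x)\big].$$
These functions are periodic when $\Omega=\mathbb T^d$. They satisfy $|\phi|\le1$, $|\chi|\le\Lambda t+\sqrt{2dat}$ and $\chi(t)=0$.

Since $\mathcal G\phi=0$, the integral $\int\phi\,\partial_su$ is constant. Since $\mathcal G(\chi+x\phi)=0$, we have $\mathcal G\chi=-f'(u)\phi-2A'(u)\nabla\phi$. Hence
$$\frac d{ds}\int\chi\cdot\nabla u=\int\phi\,\big(2\partial_su+\operatorname{div}f(u)\big).$$
Integrating over $(0,t)$ gives $2t\,|\int g\,\partial_tu(t)|\le V(2\Lambda t+\sqrt{2dat})$. This bounds $\partial_tu$, and (1) then bounds $\Delta W$. ∎

**Averages.** Let $\delta>0$ and $\varepsilon\ge C_1h$, where $C_1(d,\gamma)\ge1$ is sufficiently large. Let $\rho$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2/\varepsilon^2})$, periodized if $\Omega=\mathbb T^d$. Put $\omega=\rho*\rho$ and
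$$[g](t,\cdot)=\frac1\delta\int_t^{t+\delta}\rho*g(s)\,ds,\qquad \langle g\rangle=\rho*[g].$$
Since $|\nabla^i\rho|\le C\varepsilon^{-i}\rho$ for $i\le3$, we have
$$|\nabla^i\langle g\rangle|\le C\varepsilon^{-i}\langle|g|\rangle\qquad(i\le3),\tag{5}$$
and likewise for $[g]$. In particular, $\rho$ and $\langle|g|\rangle$ change by a factor of at most $1+Ch/\varepsilon$ over distances of order $h$. It follows that
$$\sum_K|K|\,\rho(x_K-z)\le C,\qquad \sum_K|K|\,\langle|g|\rangle(x_K)\le C\sup_s\|g(s)\|_1.\tag{6}$$

## 3. The comparison inequality

In this section and in Lemmas 6 and 7, $u$ is a smooth solution satisfying
$$\|\nabla u(t)\|_1\le V,\qquad \|\partial_tu(t)\|_1+\|\Delta W(t)\|_1\le D\qquad(t\ge0).\tag{7}$$
In the applications it is a time translate of the solution of (1). For $\xi\in\mathbb R$, define the following functions of $(t,y,\xi)$:
$$H=\langle(\xi-u)_+\rangle,\qquad \Phi_0=\langle\mathbf 1_{u<\xi}\rangle,\qquad Q=\langle f(\xi\vee u)-f(u)\rangle.$$
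The equation gives
$$R_0:=\partial_tH+\operatorname{div}Q=-\langle\mathbf 1_{u<\xi}\,\Delta W\rangle.$$
Moreover,
$$\partial_tH=\delta^{-1}\,\omega*\big((\xi-u(t+\delta))_+-(\xi-u(t))_+\big).\tag{8}$$
Together with (5), this shows that
$$|R_0(t,y,\xi)-R_0(t,y,\xi')|\le C\big(\delta^{-1}+\Lambda\varepsilon^{-1}\big)|\xi-\xi'|.\tag{9}$$

For an integrable grid function $v$, put $w=A(v)$ and
$$\mathcal D(t,v)=\sum_K\Big(|K|R_0(t,x_K,v_K)+\Phi_0(t,x_K,v_K)\sum_L\frac{|\sigma|}{d_\sigma}(w_L-w_K)\Big).$$
Also put
$$r_{KL}(c)=F_{KL}(v_K\vee c,v_L\vee c)-f(v_K\vee c)\cdot e_{KL},\qquad \mathcal B(v)=\sum_Kh_K\sum_L|\sigma|\,\|r_{KL}\|_\infty.$$

**Proposition 5.** *Let $v^n=J_k^nv^0$, where $v^0$ is any integrable grid function with the same mass as $u$. Then*
$$\begin{aligned}\|u(t_m)-v^m\|_1\le{}&\|u(0)-v^0\|_1+C\Big(\varepsilon V+\delta D+\frac{t_mkD}\delta+\frac{t_m\Lambda hV}\varepsilon\Big)\\&+\sum_{n=1}^mk\Big(\frac C\varepsilon\mathcal B(v^n)+2\mathcal D(t_{n-1},v^n)\Big).\end{aligned}$$

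*Proof.* Let $\mathcal E^n=\sum_K|K|H(t_n,x_K,v_K^n)$. Equality of the masses gives $\|u(t_n)-v^n\|_1=2\int(v^n-u(t_n))_+$. Using (7) and $|\nabla H|\le\langle|\nabla u|\rangle$, we obtain
$$\big|2\mathcal E^n-\|u(t_n)-v^n\|_1\big|\le C(\varepsilon V+\delta D).$$

The function $H$ is convex in $\xi$, with subgradient $\Phi_0$. Therefore
$$H(t_{n-1},x_K,v^n_K)-H(t_{n-1},x_K,v^{n-1}_K)\le\Phi_0(t_{n-1},x_K,v_K^n)(v_K^n-v_K^{n-1}).$$
By (6)–(8), freezing $\partial_tH$ at $t_{n-1}$ during one time step costs at most $Ck^2D/\delta$. Inserting the scheme and $\partial_tH=R_0-\operatorname{div}Q$ gives
$$\frac{\mathcal E^n-\mathcal E^{n-1}}k\le\mathcal D(t_{n-1},v^n)+\mathcal C+\frac{CkD}\delta,$$
where, with $v=v^n$ and $t=t_{n-1}$,
$$\mathcal C=-\sum_K\Big(|K|\operatorname{div}Q(x_K,v_K)+\Phi_0(x_K,v_K)\sum_L|\sigma|F_{KL}(v_K,v_L)\Big).$$

It remains to bound $\mathcal C$. Monotonicity and $\sum_L|\sigma|e_{KL}=0$ imply, for every $c$,
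$$\mathbf 1_{c<v_K}\sum_L|\sigma|F_{KL}(v_K,v_L)\ge\sum_L|\sigma|\,r_{KL}(c).$$
Since $|\nabla^2Q|\le C\Lambda\varepsilon^{-1}\langle|\nabla u|\rangle$, we may replace $|K|\operatorname{div}Q(x_K,v_K)$, at a total cost $C\Lambda hV/\varepsilon$, by
$$\int_K\operatorname{div}Q(y,v_K)\,dy=\sum_L\int_\sigma\langle q_{KL}(u)-r_{KL}(u)\rangle.$$
Here $q_{KL}(c)=F_{KL}(v_K\vee c,v_L\vee c)-f(c)\cdot e_{KL}$. These terms are antisymmetric in $K,L$, so they cancel when summed over $K$. Thus
$$\mathcal C\le\sum_K\sum_L\int_\sigma\big(\langle r_{KL}(u)\rangle(y)-\langle r_{KL}(u)\rangle(x_K)\big)dy+\frac{C\Lambda hV}\varepsilon\le\frac C\varepsilon\big(\mathcal B(v)+\Lambda hV\big).$$
Summing over $n$ completes the proof. ∎

**Smoothing in the level variable.** The main task is to estimate $\mathcal D$. We fix $t$ and suppress it. Let $\psi$ be smooth and zero on $(-\infty,0]$, with $\psi''$ a probability density supported in a short interval $(0,s_0)$. Below, $\psi$ and its derivatives are evaluated at $\zeta-W$. Define the following functions of $(y,\zeta)$:
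$$G=\langle\psi\rangle,\qquad\Phi=\partial_\zeta G=\langle\psi'\rangle,\qquad R=-\langle\psi'\Delta W\rangle,\qquad N=\langle\psi''|\nabla W|^2\rangle.$$
Then
$$\Delta G=R+N,\qquad\nabla\Phi=-\langle\psi''\nabla W\rangle,\qquad\partial_\zeta\Phi=\langle\psi''\rangle.\tag{10}$$
By (5), uniformly in $\psi$ and $\zeta$, and for $0\le i\le3$,
$$|\nabla^{i+1}G|\le C\varepsilon^{-i}\langle|\nabla W|\rangle,\qquad|\nabla^i\Phi|\le C\varepsilon^{-i},\qquad|\nabla^iR|\le C\varepsilon^{-i}\langle|\Delta W|\rangle.\tag{11}$$
As $s_0\to0$, we have $\Phi(y,A(\xi))\to\Phi_0(y,\xi)$ pointwise. Also $R(y,A(\xi))\to R_0(y,\xi)$ uniformly in $\xi$, because $R$ is a mollification in $\zeta$ of the Lipschitz function $R_0(y,A^{-1}(\zeta))$.

## 4. The diffusion term on Cartesian grids

**Lemma 6.** *On a Cartesian grid, if $|v|_{BV}\le CV$, then*
$$\mathcal D(t,v)\le C\Big(\frac{hV}\delta+\frac{\Lambda hV}\varepsilon+\frac{hD}\varepsilon+\frac{ah^2V}{\varepsilon^3}\Big).$$

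*Proof.* Fix a grid point $y$. Choose a unit vector $\nu$ such that $\nabla\Phi(y,w(y))\in\mathbb R\nu$. For each of the $2d$ vectors $e=\pm e_1,\dots,\pm e_d$, put
$$c=e\cdot\nu,\qquad\tau=e-c\nu,\qquad m=m_e=\frac{w(y+he)-w(y)}h,\qquad\mathcal L_e=\partial_e^2-c^2\Delta.$$
The quantities $\nu,c,\tau,m$ are held constant in all differentiations. Note that
$$\sum_ec^2=2,\qquad\sum_e\mathcal L_e=0,\qquad\sum_e\partial_e\mathcal L_e=0.\tag{12}$$
We evaluate functions along the segment $r\mapsto(y+re,\,w(y)+rm)$, $0\le r\le h$, and write $|_0$ for the value at $r=0$. Let $g_e(r)$ be the value of $G$ on this segment.

*Step 1: complete a square.* Define
$$Z=\langle\psi''\,|c\nabla W-m\nu|^2\rangle\ge0,\qquad B=\mathcal L_eG+2m\,\partial_\tau\Phi.$$
By (10), $Z=c^2(\Delta G-R)+2cm\,\partial_\nu\Phi+m^2\partial_\zeta\Phi$. Hence
$$g_e''=\partial_e^2G+2m\,\partial_e\Phi+m^2\partial_\zeta\Phi=Z+c^2R+B.\tag{13}$$
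Since $\tau\perp\nu$, the choice of $\nu$ gives $B|_0=\mathcal L_eG|_0$.

*Step 2: the square controls the variation of $B$.* Along the segment,
$$B'=\partial_e\mathcal L_eG+m\,\mathcal L_e\Phi+2m\,\partial_\tau(\partial_e\Phi+m\,\partial_\zeta\Phi).$$
Write $p=\nabla W$, and let $p^\perp$ be its component orthogonal to $\nu$. We have the identity
$$\mathcal L_e=(\partial_e+c\,\partial_\nu)\partial_\tau-c^2(\Delta-\partial_\nu^2).$$
Combining it with (10) gives
$$\begin{aligned}B'-\partial_e\mathcal L_eG={}&-(\partial_e+c\,\partial_\nu)\langle\psi''\,m\,\tau\cdot p^\perp\rangle+c^2\operatorname{div}\langle\psi''\,m\,p^\perp\rangle\\&+2\,\partial_\tau\langle\psi''\,m(m-e\cdot p)\rangle.\end{aligned}\tag{14}$$

Put $\theta=|cp-m\nu|$. Then
$$|c||p^\perp|\le\theta,\qquad |m-c\,\nu\cdot p|\le\theta,\qquad |m|\le\theta+|c||p|.$$
Since $m-e\cdot p=(m-c\,\nu\cdot p)-\tau\cdot p^\perp$, it follows that
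$$|m||p^\perp|\le2\theta|p|,\qquad|m|\,|m-e\cdot p|\le\theta^2+3\theta|p|.$$
Apply (5) to the outer derivatives in (14), and then the Cauchy–Schwarz inequality. This gives the key estimate
$$|B'-\partial_e\mathcal L_eG|\le\frac C\varepsilon\big(Z+\sqrt{ZN}\big).\tag{15}$$

*Step 3: absorb the error.* By (11), the derivative of $\partial_e\mathcal L_eG$ along the segment is bounded by $C\varepsilon^{-3}Y_e$, where $Y_e=\langle|\nabla W|\rangle(y)+|m_e|$. Integrating (15), we get
$$B(r)\ge\mathcal L_eG|_0+r\,\partial_e\mathcal L_eG|_0-\frac{Ch^2}{\varepsilon^3}Y_e-\frac C\varepsilon\int_0^r\big(Z+\sqrt{ZN}\big).$$
We integrate this against $(h-r)\,dr$, using that for $\varphi\ge0$,
$$\int_0^h(h-r)\int_0^r\varphi(s)\,ds\,dr\le h\int_0^h(h-r)\varphi(r)\,dr.$$
If $C_1$ is large enough, Young's inequality gives
$$Z-\frac{Ch}\varepsilon\big(Z+\sqrt{ZN}\big)\ge-\frac{C'h^2}{\varepsilon^2}N.$$
Let $I_e$ be the interval between $w(y)$ and $w(y+he)$. Along the segment, (10) and (11) give
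$$N\le\frac C\varepsilon\langle|\nabla W|\rangle(y)+C\langle|\Delta W|\rangle(y),\qquad R\ge R|_0-\operatorname*{osc}_{I_e}R(y,\cdot)-\frac{Ch}\varepsilon\langle|\Delta W|\rangle(y).$$
Inserting these estimates in (13), we find
$$\frac1{h^2}\int_0^h(h-r)g_e''\,dr\ge\frac{c^2}2R|_0+\frac12\mathcal L_eG|_0+\frac h6\partial_e\mathcal L_eG|_0-C\,\mathrm{Err}_e,\tag{16}$$
where
$$\mathrm{Err}_e=\operatorname*{osc}_{I_e}R(y,\cdot)+\frac h\varepsilon\langle|\Delta W|\rangle(y)+\frac{h^2}{\varepsilon^3}Y_e.$$

*Step 4: sum over the edges.* Let $\Delta_h$ be the standard discrete Laplacian. We have $g_e'(0)=(\partial_eG+m_e\Phi)|_0$, so $\sum_eg_e'(0)=h\,\Phi|_0\,\Delta_hw(y)$. Taylor's formula, (16) and (12) therefore give the pointwise inequality
$$R(y,w(y))+\Phi(y,w(y))\,\Delta_hw(y)\le\Delta_h\big(G(\cdot,w(\cdot))\big)(y)+C\sum_e\mathrm{Err}_e.$$
Let $s_0\to0$, multiply by $h^d$, and sum over $y$. The left side becomes $\mathcal D(t,v)$. The discrete Laplacian on the right sums to zero, since $0\le G(y,w(y))\le|w(y)|+\langle|W|\rangle(y)$ is summable. The error terms are bounded by (9), (6), (7) and
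$$h^d\sum_{y,e}|v(y+he)-v(y)|\le ChV,\qquad h^d\sum_{y,e}Y_e\le CaV.$$
This proves the lemma. ∎

## 5. Proof of Theorem 1 and Corollary 3

From now on $u$ is the solution of (1). The bound in Lemma 4 is singular at $t=0$, so we work on dyadic time intervals.

**Step 1: one time interval.** Let $\ell=\ell(t)\ge h$, $s\ge t/2$, and $m\lambda\le t$, where $\lambda>0$ and $m\geq1$ is an integer. Let $x$ be a grid function with the same mass as $u$ and with $|x|_{BV}\le CV$. We claim that
$$\|J_\lambda^mx-u(s+m\lambda)\|_1\le\|x-u(s)\|_1+CV\Big(\sqrt{h\ell}+\frac\ell t\lambda\sqrt m\Big).\tag{17}$$

By Lemma 4, $u(s+\cdot)$ satisfies (7) with $D=CV\ell/t$. Since $|r_{KL}|\le\Lambda|v_K-v_L|$, we have $\mathcal B(J_\lambda^nx)\le C\Lambda hV$. Proposition 5 and Lemma 6 bound the increase of the error by
$$C\Big(\varepsilon V+\delta D+\frac{m\lambda^2D}\delta+t\Big(\frac{hV}\delta+\frac{\Lambda hV}\varepsilon+\frac{hD}\varepsilon+\frac{ah^2V}{\varepsilon^3}\Big)\Big).$$
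Choose
$$\varepsilon=C_1\sqrt{h\ell},\qquad\delta=t\sqrt{h/\ell}+\lambda\sqrt m.$$
Since $\Lambda t\le\ell$ and $at\le\ell^2$, this gives (17).

**Step 2: the explicit scheme.** We show that (17), with $\lambda=k$, also holds for $E_k^m$. Since $E_k$ is nonexpansive and $\|\Pi u(s)-u(s)\|_1\le CV\sqrt{h\ell}$, it suffices to take $x=\Pi u(s)$.

Put $\lambda'=k\sqrt m\le t$ and $y=J_{\lambda'}x$. Lemma 4 and (17), applied to one step of length $\lambda'$, give
$$\|y-x\|_1\le CV\big(\sqrt{h\ell}+\ell\lambda'/t\big).$$
The nonlinear Chernoff lemma [16] states the following. If $E$ is a nonexpansive map of a Banach space and $S$ is the semigroup generated by $E-I$, then $\|E^my-S(m)y\|\le\sqrt m\,\|Ey-y\|$.

In our case $\sqrt m\,\|E_ky-y\|_1=\lambda'\|\mathcal A_hy\|_1=\|y-x\|_1$. Consequently,
$$\|E_k^mx-S_h(mk)x\|_1\le3\|y-x\|_1.$$
Letting the step size tend to zero in (17), with the elapsed time fixed, gives $\|S_h(mk)x-u(s+mk)\|_1\le CV\sqrt{h\ell}$. The claim follows.

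**Step 3: the initial layer.** Let $\varphi$ be a standard spatial mollifier of width $r$. For $|v|_{BV}\le CV$ we have
$$\|v-\varphi*v\|_1\le CrV,\qquad\|\varphi*\mathcal A_hv\|_1\le C(\Lambda+a/r)V.$$
The second bound follows by moving one difference quotient of $\Delta_h$ onto $\varphi$. Taking $r=\sqrt{at_m}$ gives $\|v^m-v^0\|_1\le CV\ell(t_m)$ for both fully discrete schemes. With Lemma 4, this yields
$$\|u(t_m)-v^m\|_1\le CV\big(h+\ell(t_m)\big).\tag{18}$$

**Step 4: summation.** Given $n\ge1$, put $n_0=n$ and $n_{i+1}=\lceil n_i/2\rceil$. Stop at the first index $i_*$ for which $n_{i_*}=1$ or $\ell(t_{n_{i_*}})\le h$. By (18), the error at step $n_{i_*}$ is at most $CV(h+\Lambda k+\sqrt{ak})$.

For $i<i_*$, apply (17) with $t=t_{n_i}$, $s=t_{n_{i+1}}$ and $\lambda=k$. Between these two times the error increases by at most
$$CV\Big(\sqrt{h\,\ell(t_{n_i})}+\Lambda\sqrt{kt_{n_i}}+\sqrt{ak}\Big).$$
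Since $n_{i+1}\le\frac23n_i$, the first two terms sum geometrically, and $i_*\le C\log(n+1)$. This proves (4) for both the implicit and the explicit scheme.

Letting $k\to0$ with $t_n$ fixed proves (3) for the semi-discrete scheme. For the explicit scheme, the CFL condition gives $\Lambda k\le h$ and $ak\le h^2$. Hence
$$\Lambda\sqrt{kt_n}\le\sqrt{h\Lambda t_n},\qquad\sqrt{ak}\,\log(n+1)\le C\sqrt{ak}\,n^{1/4}\le Ch^{1/2}(at_n)^{1/4},$$
so (4) reduces to (3). ∎

**Proof of Corollary 3.** We may assume $\bar u=\int u_0>0$. The entropy–dissipation inequality proved in [3, Section 3.3], for the quadratic entropy, gives
$$\|v^n-\bar u\|_2^2\le(1+\lambda k)^{-n}\|u_0-\bar u\|_2^2,$$
with $\lambda>0$ independent of $h$ and $k$. It is stated there for Neumann conditions, and the additional periodic faces only add dissipation. By Theorem 1 and passage to the limit, $u$ also converges exponentially to $\bar u$.

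The error is therefore at most $h$ when $t_n\ge C|\log h|$. For smaller $t_n$, use (4) with $\Lambda=0$ and $\sqrt k\log(n+1)\le Ch^{1/2}t_n^{1/4}$. ∎

## 6. Unstructured meshes

On an unstructured mesh we have neither opposite edges nor a $BV$ bound for the numerical solution. The following estimate needs no information about $v$ at all.

**Lemma 7.** *On an admissible mesh of $\mathbb T^d$ satisfying (2), and for $u$ satisfying (7), every grid function $v$ satisfies*
$$\mathcal D(t,v)\le C\Big(\frac h\varepsilon\Big)^{2/3}\Big(\frac{aV}\varepsilon+D\Big).$$

*Proof.* Orient each face $\sigma=K|L$ so that $w_K\le w_L$, and put
$$e_\sigma=e_{KL},\qquad I_\sigma=[w_K,w_L],\qquad m_\sigma=(w_L-w_K)/d_\sigma.$$
By (10) and summation by parts, $\mathcal D$ is the limit as $s_0\to0$ of
$$\mathcal D_\psi=\sum_K|K|(\Delta G-N)(x_K,w_K)-\sum_\sigma|\sigma|m_\sigma\big(\Phi(x_L,w_L)-\Phi(x_K,w_K)\big).$$

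*Step 1: localization.* For $z\in\mathbb T^d$, define
$$\mu(\zeta)=[\psi''](z),\qquad j(\zeta)=[\psi''\nabla W](z),\qquad\alpha(\zeta)=[\psi''|\nabla W|^2](z).$$
Their convolutions with $\rho$ in $z$ are $\partial_\zeta\Phi$, $-\nabla\Phi$ and $N$, respectively. The Cauchy–Schwarz inequality gives $|j|^2\le\mu\alpha$.

The function $\alpha$ has compact support and satisfies $\alpha'=-\operatorname{div}_zj+[\psi''\Delta W]$. Setting $\mathcal N(z)=\int|\alpha'|\,d\zeta$, we obtain from (5) and (7)
$$0\le\alpha\le\mathcal N,\qquad\int\mathcal N\,dz\le C(aV/\varepsilon+D).\tag{19}$$

Put $\rho_K=\rho(x_K-z)$ and $\rho_\sigma=\min(\rho_K,\rho_L)$. Let $\rho_\sigma'$ and $\rho_\sigma''$ be the means of $\rho(\cdot-z)$ over $\sigma$ and over the segment $[x_K,x_L]$. Each of $\rho_K,\rho_L,\rho'_\sigma,\rho''_\sigma$ differs from $\rho_\sigma$ by at most $\eta\rho_\sigma$, where $\eta=Ch/\varepsilon\le1$.

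By (11), up to an error $ChaV/\varepsilon^2$, the sum $\sum_K|K|\Delta G(x_K,w_K)$ equals
$$\sum_K\int_K\Delta G(y,w_K)\,dy=\int\sum_\sigma|\sigma|\rho_\sigma'\int_{I_\sigma}j\cdot e_\sigma\,d\zeta\,dz.$$
For $\zeta\in I_\sigma$, pass from $(x_K,w_K)$ to $(x_L,w_L)$ through $(x_K,\zeta)$ and $(x_L,\zeta)$. This shows that
$$\Phi(x_L,w_L)-\Phi(x_K,w_K)\ge\int\Big(\rho_\sigma\int_{I_\sigma}\mu-d_\sigma\rho_\sigma''\,j(\zeta)\cdot e_\sigma\Big)dz.$$
We average this inequality over $\zeta\in I_\sigma$. For $\zeta$ that is not a value of $w$, define
$$P(\zeta)=\sum_{I_\sigma\ni\zeta}|\sigma|\rho_\sigma,\qquad b(\zeta)=\sum_{I_\sigma\ni\zeta}|\sigma|\rho_\sigma'e_\sigma=-\int_{\{w>\zeta\}}\nabla\rho(y-z)\,dy.$$
We have then proved that
$$\mathcal D_\psi\le\int\mathcal I\,dz+\frac{ChaV}{\varepsilon^2},\tag{20}$$
where
$$\mathcal I=2\int\sqrt{\mu\alpha}\,(|b|+\eta P)\,d\zeta-\sum_\sigma|\sigma|\rho_\sigma m_\sigma\int_{I_\sigma}\mu-\sum_K|K|\rho_K\,\alpha(w_K).$$
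The sets $\{w>\zeta\}$ are nested, so the last formula for $b$ gives
$$\sup|b|+\operatorname{Var}b\le2\|\nabla\rho\|_1\le C/\varepsilon.\tag{21}$$
By (19) and (20), it suffices to show that $\mathcal I\le C\kappa\mathcal N$ for each $z$, where $\kappa=\eta^{2/3}\ge\eta$.

*Step 2: choose a direction at each level.* Call the open intervals between consecutive values of $w$ *gaps*. On a gap $U$, the functions $b$ and $P$ take constant values $b_U$ and $P_U$. Call $U$ *good* if $|b_U|>\sqrt\kappa\,P_U$. Removing the good gaps from $[\min w,\max w]$ leaves finitely many closed intervals, possibly single points, which we call *blocks*.

Define $M(\zeta)=\tilde\alpha(\zeta)\,\nu(\zeta)\otimes\nu(\zeta)$ as follows.

* On a good gap, $\tilde\alpha=\alpha$ and $\nu=b/|b|$.
* On a block, $\tilde\alpha$ is the minimum of $\alpha$ over the block, and $\nu$ is taken from the preceding good gap. For the first block, use the first good gap. If there is no good gap, use any unit vector.

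Thus $M\ge0$, $\operatorname{tr}M\le\alpha$, and $M$ is constant on each block.

For a good gap $U$, let $U^-$ be the preceding good gap, with $U^-=U$ for the first one. Let $U^*$ be the union of $U$ and its two adjacent blocks. Then
$$\operatorname*{osc}_{\overline U}M\le\int_{U^*}|\alpha'|+2\mathcal N|\nu_U-\nu_{U^-}|,\qquad|b_U|\,|\nu_U-\nu_{U^-}|\le2|b_U-b_{U^-}|.$$
Each point lies in at most two of the sets $U^*$. Using (21), we deduce that
$$\sum_\sigma|\sigma|\rho_\sigma\operatorname*{osc}_{I_\sigma}M\le\sum_{U\text{ good}}P_U\operatorname*{osc}_{\overline U}M\le\frac1{\sqrt\kappa}\sum_{U\text{ good}}|b_U|\operatorname*{osc}_{\overline U}M\le\frac{C\mathcal N}{\varepsilon\sqrt\kappa}.\tag{22}$$

*Step 3: an inequality at each level.* Put $A_\sigma(\zeta)=e_\sigma\cdot M(\zeta)e_\sigma+8\kappa\mathcal N$. We claim that on every gap,
$$\sqrt\alpha\,(|b|+\eta P)\le\sum_{I_\sigma\ni\zeta}|\sigma|\rho_\sigma\sqrt{A_\sigma}.\tag{23}$$
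On a good gap,
$$|b|+\eta P=b\cdot\nu+\eta P\le\sum_{I_\sigma\ni\zeta}|\sigma|\rho_\sigma\big(|e_\sigma\cdot\nu|+2\eta\big),$$
and $(|e_\sigma\cdot\nu|+2\eta)^2\le(e_\sigma\cdot\nu)^2+8\kappa$. On any other gap, $|b|+\eta P\le2\sqrt\kappa\,P$. Since $\alpha\le\mathcal N$, (23) follows in both cases.

For $m_\sigma>0$, use $2\sqrt{\mu A_\sigma}\le m_\sigma\mu+A_\sigma/m_\sigma$ and $|I_\sigma|=m_\sigma d_\sigma$. The terms containing $\mu$ in $\mathcal I$ cancel, and we are left with
$$\mathcal I\le\sum_\sigma|\sigma|d_\sigma\rho_\sigma\sup_{I_\sigma}A_\sigma-\sum_K|K|\operatorname{tr}M_K,\qquad M_K:=\rho_KM(w_K).\tag{24}$$

*Step 4: the geometry of the mesh.* Let $x_\sigma$ be the barycentre of $\sigma$. The divergence theorem gives $|K|\operatorname{tr}M_K=\sum_L|\sigma|\,e_{KL}\cdot M_K(x_\sigma-x_K)$. Summing over $K$ and using $x_L-x_K=d_\sigma e_\sigma$, we get
$$\sum_K|K|\operatorname{tr}M_K=\sum_\sigma|\sigma|\Big(d_\sigma\,e_\sigma\cdot M_Ke_\sigma+e_\sigma\cdot(M_K-M_L)(x_\sigma-x_L)\Big).$$
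Both $d_\sigma$ and $|x_\sigma-x_L|$ are at most $h_K+h_L$. Also $|M_K-M_L|\le\rho_\sigma(\operatorname{osc}_{I_\sigma}M+\eta\mathcal N)$. Hence (24) implies
$$\mathcal I\le C\sum_\sigma|\sigma|(h_K+h_L)\rho_\sigma\Big(\operatorname*{osc}_{I_\sigma}M+\kappa\mathcal N\Big).$$
By (2) and (6), $\sum_\sigma|\sigma|(h_K+h_L)\rho_\sigma\le\gamma\sum_K|K|\rho_K\le C$. With (22), we conclude that
$$\mathcal I\le C\big(\eta\kappa^{-1/2}+\kappa\big)\mathcal N\le C\kappa\mathcal N.\qquad∎$$

**Proof of Theorem 2.** We first bound $\mathcal B$ by the classical weak $BV$ argument [2, 9]. Set
$$\Theta_\sigma(v)=\int_{v_L}^{v_K}\big(F_{KL}(v_K,v_L)-F_{KL}(s,s)\big)\,ds\ge0.$$
This expression is symmetric in $K$ and $L$. The terms $F_{KL}(s,s)$ contribute zero to $\sum_\sigma|\sigma|\Theta_\sigma$, because $\sum_L|\sigma|e_{KL}=0$. Multiplying the scheme by $|K|v_K^n$, summing, and discarding the nonnegative diffusion term therefore gives
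$$\sum_{n\ge1}k\sum_\sigma|\sigma|\,\Theta_\sigma(v^n)\le\tfrac12\|u_0\|_2^2.$$

Fix $c$, and put $p=v_K\vee c$ and $q=v_L\vee c$. If $p=q$, then $r_{KL}(c)=0$. Otherwise the interval between $p$ and $q$ lies between $v_K$ and $v_L$. On this interval, monotonicity gives
$$|F_{KL}(v_K,v_L)-F_{KL}(s,s)|\ge|F_{KL}(p,q)-F_{KL}(p,s)|.$$
The right side is $\Lambda$-Lipschitz in $s$, vanishes at $q$, and equals $|r_{KL}(c)|$ at $p$. Hence $\|r_{KL}\|_\infty^2\le2\Lambda\Theta_\sigma$. The Cauchy–Schwarz inequality and (2) now yield
$$\sum_{0<t_n\le T}k\,\mathcal B(v^n)\le C\sqrt{\Lambda Th}\,\|u_0\|_2.\tag{25}$$

From here on, $C$ may depend on the quantities listed in Theorem 2. Take $\varepsilon=C_1(h+k)^{1/4}$ and $\delta=\varepsilon^2$, and put $\tilde u(t)=u(t+\varepsilon^2)$. By Lemma 4, $\tilde u$ satisfies (7) with $D=C/\varepsilon$, and $\|\tilde u(t)-u(t)\|_1\le C\varepsilon$ for all $t\geq0$.

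Apply Proposition 5 to $\tilde u$, and use Lemma 7 and (25). For $t_n\le T$ we obtain
$$\|u(t_n)-v^n\|_1\le C\Big(\varepsilon+\frac k{\varepsilon^3}+\frac{\sqrt h}\varepsilon+\frac{h^{2/3}}{\varepsilon^{5/3}}\Big)\le C\varepsilon.\qquad∎$$

**Remark.** I do not claim that the exponent $1/4$ in Theorem 2 or the logarithm in (4) is optimal. Improving the former would also improve the general rate known for nonlinear scalar conservation laws on these meshes.
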